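# The Koblitz–Zywina conjecture for CM elliptic curves holds for almost all cofactors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ have complex multiplication. Koblitz and Zywina conjectured an asymptotic formula for the number of primes $p\le x$ such that $\#E(\mathbb F_p)/t$ is prime. We prove this formula unconditionally for all but a proportion $\varepsilon$ of the cofactors $t\le(\log x)^{B(\varepsilon)}$. We also prove the Poisson–Dirichlet law and cancellation of the Liouville function for the orders $\#E(\mathbb F_p)$. With the recent quasi-Riemann hypothesis for number fields, this gives primitive points, in the sense of Lang and Trotter, for a positive proportion of primes.

## 1. Introduction

Let $E/\mathbb Q$ have conductor $N_E$ and CM by an order in $K$, and put $n_p=\#E(\mathbb F_p)$. Let $\pi_{E,t}(x)$ count the ordinary primes $p\le x$ for which $n_p/t$ is prime. Koblitz's conjecture [Ko], as refined by Zywina [Zy], predicts
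$$\pi_{E,t}(x)\sim C_{E,t}\frac{x}{\log^2x},\qquad C_{E,t}=\lim_{z\to\infty}\delta_t(z)\prod_{\ell\le z}\Big(1-\frac1\ell\Big)^{-1},$$
whenever $C_{E,t}>0$. Here $\delta_t(z)$ is the density, among all primes, of the ordinary $p$ for which $n_p/t$ is an integer with no prime factor up to $z$.

### Previous results

Balog, Cojocaru and David [BCD] proved Koblitz's conjecture on average over curves. For a fixed CM curve, sieves give almost primes. Cojocaru [Coj] obtained at most five prime factors. Iwaniec and Jiménez Urroz [IJ, JU] stated at most two, after removal of a fixed divisor. Xie [Xie] found a gap in that argument, and Lee [Lee] repaired it for $y^2=x^3-x$. These methods cannot determine the parity of the number of prime factors.

Barbulescu and Jouve [BJ] counted smooth values of $n_p$ under an Elliott–Halberstam conjecture. Lang and Trotter [LT] conjectured that a rational point of infinite order generates $E(\mathbb F_p)$ for a positive proportion of primes, barring local obstructions. Gupta and Murty [GM] treated the ordinary primes of CM curves under GRH. Their unconditional results need rank at least six.

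For shifted *rational* primes much more was proved in 2026. OpenAI obtained the Poisson–Dirichlet law for $p-1$ [O1] and the infinitude assertion in Artin's conjecture [O2]. Building on [O1] and on work of Lü, Wang and Wu, Hughes [Hu] treated multiplicative functions at $p+\nu$. He also counted prime pairs $p+\nu=tq$ summed over $t$ with multiplicative weights, and reached multipliers of polylogarithmic size. These results do not cover the ordinary primes of an elliptic curve, and they do not give the count for an individual $t$.

### New results

Only norms of ideals can have $C_{E,t}>0$. We therefore weight $t$ by the number $r_K(t)$ of ideals of norm $t$. The $t\le T$ with $C_{E,t}>0$ have total weight $\asymp_E T$.

**Theorem 1.** *For every $\varepsilon>0$ there is $B_0(\varepsilon)$ with the following property. Fix a CM curve $E/\mathbb Q$ and $B\ge B_0$, and put $T=(\log x)^B$. For large $x$,*
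$$\pi_{E,t}(x)=\Big(1+O\Big(\frac{\log\log x}{\log x}\Big)\Big)C_{E,t}\frac{x}{\log^2x}$$
*for every $t\le T$ with $C_{E,t}>0$, outside a set of total weight at most $\varepsilon T$.*

Choose any ordinary prime $p_0\nmid 2N_E$. Let $t_0$ be the largest divisor of $n_{p_0}$ composed of primes dividing $2N_E$. For $y^2=x^3-x$ and $p_0=5$ this gives $t_0=8$.

**Theorem 2.** *There is an absolute constant $m_0$ such that, for each $m\ge m_0$, the number $n_p/t_0$ is a product of exactly $m$ distinct primes for $\gg x/\log^2x$ ordinary primes $p\le x$. One can also require the largest of these $m$ primes to exceed $p/(\log p)^{B}$, where $B$ depends only on $m$.*

**Theorem 3.** *Let $p$ be a uniformly random ordinary prime up to $x$, and let $q_1\ge q_2\ge\cdots$ be the prime factors of $n_p$. Then $(\log q_i/\log p)_i$ converges in distribution to the Poisson–Dirichlet law $\mathrm{PD}(1)$. In particular, $n_p$ is $p^{1/u}$-smooth with limiting probability $\rho(u)$, where $\rho$ is Dickman's function. Moreover, the mean of the Liouville function $\lambda(n_p)$ tends to $0$.*

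The next theorem, and no other, uses a result from recent preprints:

**(QRH)** No Dedekind zeta function vanishes in $\Re s>31/32$.

This is due to Cureton and Thorner [CT], following OpenAI [O3], and was improved by Liu [Liu].

**Theorem 4** (using QRH)**.** *Let $\mathbf P\in E(\mathbb Q)$ have infinite order. The primes for which the index of $\langle\mathbf P\rangle$ in $E(\mathbb F_p)$ divides $t_0$ have positive lower density. In particular, if $\gcd(n_{p_0},2N_E)=1$ for a single ordinary prime $p_0\nmid2N_E$, then $\mathbf P$ generates $E(\mathbb F_p)$ for a positive proportion of primes.*

For example, $y^2=x^3+2$ has $n_{13}=19$, so this applies to its point $(-1,1)$.

The proof also works over $\mathbb Z$, where the analogue of Theorem 1 appears to be new as well.

**Theorem 5.** *Fix $\nu\ne0$, $\varepsilon>0$ and $B\ge B_0(\varepsilon)$. For large $x$ and all but $\varepsilon T$ positive integers $t\le T=(\log x)^B$,*
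$$\sum_{1\le h\le x/t}\Lambda(h)\Lambda(th+\nu)=\big(\mathfrak S(t)+O(1/\log x)\big)\frac xt,$$
*where $\mathfrak S(t)$ is the Hardy–Littlewood singular series.*

The exceptional sets depend on $x$. The conjecture for a fixed $t$ remains open, and nothing is proved here about curves without CM.

### Method

We have $n_p=|\pi-1|^2$ for a Frobenius element $\pi$, so we study primes $th+1$ in a quadratic ring. The following ideas come from [O1], which has precedents in [HR]:

- the reduction to a determinant equation;
- the padding by auxiliary primes;
- the removal of badly shaped lattices;
- the division into major and minor arcs.

The major arcs use the method of Matomäki and Radziwiłł [MR].

The new step is the minor-arc bound in §§5–6. We regard the determinant operator as a random submatrix of a matrix that Fourier analysis controls, and apply the matrix Chernoff inequality. This replaces the combinatorial analysis of closed walks. It works in quadratic rings and for typical multipliers $t$. It also allows *arbitrary* signs on the multipliers, which is what isolates individual $t$.

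## 2. Notation and the main estimate

Let $\mathcal O$ be $\mathbb Z$ (with $d=1$, $K_\infty=\mathbb R$) or the ring of integers of an imaginary quadratic field of class number one (with $d=2$, $K_\infty=\mathbb C$). Put $\mathcal Nn=|n|^d$ and $w=|\mathcal O^\times|$. Let $\varrho$ be the residue of the Dedekind zeta function at $1$.

The functions $\Lambda,\mu,\tau,\varphi$ are those of ideals, and sums over moduli run over ideals. We fix a generator of each prime ideal. We write $n\sim N$ for $N<|n|\le2N$. Put $\mathrm e(z)=\exp(2\pi i\operatorname{Tr}(z/\mathfrak d))$, where $\mathfrak d$ generates the different. This identifies the dual of $\mathcal O$ with $K_\infty/\mathcal O$.

The characters of $K_\infty^\times$ are $\xi(z)=|z|^{iu}(z/|z|)^v$, with $v\in\{0,1\}$ if $d=1$. We put $|\xi|=|u|+|v|$ and $\hat\alpha(\xi)=\sum_n\alpha_n\xi(n)$.

Throughout, $L=\log x$. An element is *small* if it is bounded by a fixed power of $L$. A nonzero small element has $O(L)$ divisors. Implied constants may depend on all fixed parameters and are ineffective, but the exponents in $L^{O(1)}$ and $Y^{O(1)}$ are absolute.

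We use four standard facts.

**(D) Divisor bound.** For small $r$ and $x^{1/50}\le X\le x^2$, the sum of $\tau(n)^4$ over $0<\mathcal Nn\le X$ in any class modulo $r$ is $\ll XL^{O(1)}/\mathcal Nr$.

**(LS) Large sieve.** If $\theta_i\in K_\infty/\mathcal O$ are $\delta$-separated, the matrix $(\mathrm e(\theta_in))_{i,\,|n|\le N}$ has squared norm $\ll(N+\delta^{-1})^d$. If $\alpha$ is supported on $0<|n|\le N$, the integral of $|\hat\alpha|^2$ over a ball of radius $R\ge1$ is $\ll(N+R)^d\|\alpha\|_2^2$.

**(SW) Siegel–Walfisz.** For small $r$ and $x^{1/50}\le X\le x$, the sum of $\Lambda(n)$ over $0<\mathcal Nn\le X$ in a reduced class modulo $r$ is $wX/\varphi(r)+O(XL^{-A})$, for every $A$.

**(M) Möbius cancellation.** For small $r$, $x^{1/30}\le M\le x$, $|\xi|\le x^5$ and every $A$,
$$\sum_{0<|m|\le M,\ m\equiv m_1\ (r)}\mu(m)\xi(m)\ll M^dL^{-A}.$$
The same holds with $\lambda(\mathcal Nm)$ in place of $\mu(m)$. This follows from Siegel's theorem and the Vinogradov–Korobov zero-free region, due to Coleman [Col] for Hecke characters.

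Let $c_r(n)=\sum^*_{u\bmod r}\mathrm e(un/r)$ be the Ramanujan sum. Our model for $\Lambda$ is
$$\Lambda_Q(n)=\frac1\varrho\sum_{\mathcal Nr\le Q}\frac{\mu(r)}{\varphi(r)}c_r(n).$$

Let $C_0\ge1000$ be an absolute constant, to be fixed in §4. Call $t\in\mathcal O$ **$(k,j)$-factorable** if $t=ap$, where

- $a$ is divisible by primes $\ell_1,\dots,\ell_k$ with $|\ell_1|\ge L^k$ and $|\ell_{i+1}|\ge2|\ell_i|$;
- $p$ is a product of between $1$ and $j$ primes, each of absolute value at least $|a|^{C_0}$.

From here to the end of §6, the letters $p$ and $q$ denote such products.

**Theorem 6.** *Given $A$ and $j$, there is $k_0(A,j)$ with the following property. Fix $k\ge k_0$, $B>0$, $\nu\in\mathcal O\setminus\{0\}$ and a class $n_0\bmod f$. Put $Q=L^B$. Uniformly for $|F|\le1$,*
$$\sum_{\substack{\mathcal Nt\le Q\\ t\ (k,j)\text{-factorable}}}\Bigg|\sum_{\substack{0<\mathcal N(th)\le x\\ th+\nu\equiv n_0\ (f)}}F(h)\,(\Lambda-\Lambda_Q)(th+\nu)\Bigg|\ll xL^{-A}.$$

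## 3. Reduction to a determinant equation

Splitting $t$ and $h$ into classes modulo $f$ removes the congruence. Choose one factorization of each $t$, and replace the absolute values by coefficients $|c(a,p)|\le1$. Split the variables into $O(L)$ dyadic boxes. After decreasing $j$ if necessary, a box has the form
$$a=a_0\ell_1\cdots\ell_k,\quad a_0\sim Y_0,\quad \ell_i\in\mathcal P_i;\qquad p=p_1\cdots p_j,\quad p_i\sim P_i.$$
Here $\mathcal P_i$ consists of all our prime generators $\ell\sim Y_i$, and these sets are disjoint. Put $Y=Y_0\cdots Y_k$ and $P=P_1\cdots P_j$. Then
$$Y_1,\dots,Y_k\gg L^k,\qquad P_i\gg Y^{C_0},\qquad P^d\le Q.$$

We regard $a$ and $p$ as tuples; each product arises from $O(1)$ tuples. We take $k$ so large that $Y$ exceeds $L^{j+1}$ and every factor $L^{O(1)}$ below. It suffices to save an arbitrary power of $L$ in each box.

With truncations at norm $U=x^{1/10}$, Vaughan's identity reads $\Lambda=\Lambda_{\le U}+\Lambda^\sharp+\Lambda^\flat$, where
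$$\Lambda^\sharp=\mu_{\le U}*\log\mathcal N-\mu_{\le U}*\Lambda_{\le U}*1,\qquad \Lambda^\flat=\mu_{>U}*(\Lambda_{>U}*1).$$
The term $\Lambda_{\le U}$ is negligible.

### 3.1. The term $\Lambda^\sharp-\Lambda_Q$

Insert $1_{e\mid n}=(\mathcal Ne)^{-1}\sum_{r\mid e}c_r(n)$ to obtain
$$\Lambda^\sharp(n)=\sum_{\mathcal Nr\le U^2}(\lambda_r\log\mathcal Nn+\lambda_r')c_r(n),\qquad \lambda_r,\lambda'_r\ll L^2/\mathcal Nr.$$
For small $r$ and every $A'$, the prime ideal theorem gives
$$\sum_{\mathcal Ne\le U,\ r\mid e}\frac{\mu(e)}{\mathcal Ne}\ll L^{-A'},\qquad -\sum_{\mathcal Ne\le U,\ r\mid e}\frac{\mu(e)\log\mathcal Ne}{\mathcal Ne}=\frac{\mu(r)}{\varrho\,\varphi(r)}+O(L^{-A'}).$$
The first estimate also handles $\mu_{\le U}*\Lambda_{\le U}$, once the argument of $\Lambda$ is fixed. So the terms with $\mathcal Nr\le Q$ sum to $\Lambda_Q(n)+O(L^{-A})$.

For the other terms, fix $a$ and absorb it into $h$. Also absorb $\log\mathcal N(ph+\nu)=\log\mathcal Np+\log\mathcal Nh+O(|ph|^{-1})$ into the coefficients. It suffices to prove, for bounded $\gamma,F$ and $|\lambda_r|\le1/\mathcal Nr$, that
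$$\sum_{0<\mathcal N(ph)\le x}\gamma_pF(h)\sum_{Q<\mathcal Nr\le U^2}\lambda_rc_r(ph+\nu)\ll xY^{-10}.\tag{3.1}$$

We have $|c_r(n)|\le\mathcal N\gcd(r,n)$ and $p_i\nmid ph+\nu$. Thus the terms with $p_i\mid r$ contribute $O(L\,\tau(ph+\nu)P_i^{-d})$ to the inner sum, which is acceptable by (D).

If $(r,p)=1$, then $c_r(ph+\nu)=\sum_u^*\mathrm e(uh/r)\,\mathrm e(u\nu p^{-1}/r)$, with the inverse taken modulo $r$. Separate $p$ and $h$ by Perron's formula. By (LS) and orthogonality,
$$\sum_{\mathcal Nh\le x/P^d}\Big|\sum_r\lambda_r\sum_{(p,r)=1}\gamma_pc_r(ph+\nu)\Big|^2\ll\frac{x}{P^d}\sum_{Q<\mathcal Nr\le U^2}\frac{\#\{p,p':\nu p\equiv\nu p'\ (r)\}}{\mathcal Nr}\ll xL,$$
because $Q\ge P^d$. By Cauchy's inequality these terms contribute $O(xP^{-d/2}L^{O(1)})$. This proves (3.1).

### 3.2. The term $\Lambda^\flat$

Change the cutoff to $\mathcal N(aph+\nu)\le x$, at a cost $x^{1/2+o(1)}$. Split the two factors of $\Lambda^\flat$ dyadically, and separate them by Perron's formula truncated at height $x^3$. At the cost of a factor $L^{O(1)}$, we obtain 1-bounded sequences $\alpha$ and $\beta$ supported on $m\sim M$ and $n\sim N$. After possibly swapping them,
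$$x^{1/30}\le M\le N,\qquad X:=(MN)^d\le x.$$
By (M), one of the two sequences is **oscillating**. This means that, after restriction to any class of small modulus, its transform is smaller than the trivial bound $M^d$ (respectively $N^d$) by every power of $L$, uniformly for $|\xi|\le x^4$.

By Cauchy's inequality in $h$, it suffices to prove, for any prescribed $A$ and large $k$, that
$$\sum_h\Big|\sum_{a,p}c(a,p)\sum_{mn=aph+\nu}\alpha_m\beta_n\Big|^2\ll X(YP)^dL^{-A}.\tag{3.2}$$

Expand the square, writing the second equation as $m'n'=bqh+\nu$. By (D), each $(a,p,b,q)$ contributes $O(X(YP)^{-d}L^{O(1)})$. We may therefore discard the terms in which $pq$ is not squarefree. We may also discard those with $\mathcal N\gcd(a,b)>L^{A_1}$, where $A_1=A+O(1)$.

Fix $e=\gcd(a,b)$. If $k>A_1$, then $e$ divides $a_0$ and $b_0$. The two equations have a common solution $h$ exactly when
$$(b/e)q(mn-\nu)=(a/e)p(m'n'-\nu),\qquad mn\equiv m'n'\equiv\nu\pmod e.$$
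Split $m,n,m',n'$ into classes modulo $e$. Rename $a/e$, $b/e$ and $Y_0/|e|$ as $a$, $b$ and $Y_0$. This costs a factor $O(L^{5A_1})$ in total.

Finally, colour the primes independently at random with $2j$ colours. The distinct primes $q_1,\dots,q_j,p_1,\dots,p_j$ receive the colours $1,\dots,2j$ in order with probability $(2j)^{-2j}$. By averaging, we may assume that these primes range over $2j$ pairwise disjoint sets. We call these sets **slots**.

For a function $\kappa$ on $\mathcal O$, put
$$\Sigma(\kappa)=\sum_{(a,b)=1}\sum_{p,q}c(a,p)c'(b,q)\sum_{m,n,m',n'}\alpha_m\beta_n\alpha'_{m'}\beta'_{n'}\,\kappa\big(bq(mn-\nu)-ap(m'n'-\nu)\big).$$
All coefficients are 1-bounded, and each of the pairs $(\alpha,\beta)$ and $(\alpha',\beta')$ has an oscillating member. Let $\kappa_0$ be the indicator of $0$. Then (3.2), and hence Theorem 6, follows from the next estimate on taking $k$ large.

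**Proposition 7.** $\Sigma(\kappa_0)\ll L^{j-k/10}X(YP)^d$.

Let $\Phi$ be smooth and supported in the unit ball of $K_\infty$. Let it have integral $1$ for the measure that gives $\mathcal O$ covolume $1$. Let $\Theta$ be the set of fractions $u/r$ modulo $\mathcal O$ with $|r|\le Y^4$. Put
$$H=P/Y^{12},\qquad \kappa_1(n)=H^{-d}\Phi(n/H)\sum_{\theta\in\Theta}\mathrm e(\theta n),\qquad \kappa=\kappa_0-\kappa_1.$$
The set $\Theta$ is $Y^{-8}$-separated and has $O(Y^{8d})$ elements. Thus $\kappa$ is supported on $|n|\le P$, and
$$|\kappa_1|\ll(Y^{20}/P)^d,\qquad \sum_n|\kappa(n)|\ll Y^{8d}.\tag{3.3}$$
By Poisson summation, the additive transform $\tilde\kappa(\theta)=\sum_n\kappa(n)\mathrm e(-\theta n)$ satisfies
$$\tilde\kappa(\theta)\ll1\ \text{ always},\qquad \tilde\kappa(\theta)\ll Y^{-8}\ \text{ if }\operatorname{dist}(\theta,\Theta)\ll Y^4/P.\tag{3.4}$$
We bound $\Sigma(\kappa_1)$ in §4 and $\Sigma(\kappa)$ in §§5–6.

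## 4. The major arcs

**Lemma 8.** *Let $C\ge1$, and let $C_0$ be large in terms of $C$. Let $\gamma$ be 1-bounded on the tuples $q$, and let $\mathcal B\subset\{|\xi|\le x^3\}$ be a ball of radius $MN$. Then*
$$\int_{\mathcal B}|\hat\gamma\hat\alpha\hat\beta|^2\,d\xi\ll P^{2d}X^2Y^{-C}.$$

*Proof.* The argument does not use $M\le N$, so we may assume that $\alpha$ is oscillating. Let $V\ge0$ be a smooth majorant of $1_{[1,2]}$, compactly supported in $(0,\infty)$. We first show that, for an absolute $\delta>0$,
$$S(\xi):=\sum_nV(|n|/N)\xi(n)\ll N^d\big((1+|\xi|)^{-3}+x^{-\delta}\big)\qquad(|\xi|\le2x^3).\tag{4.1}$$

For $|\xi|\ll N^{1/2}$, compare the sum with its integral. Otherwise write $\xi(n)=\exp(i\Re(\zeta\log n))$ with $|\zeta|\asymp|\xi|$. Choose an integer $2\le s\le100$ with $N^{-3/2}<|\zeta|N^{-s}\le N^{-1/2}$. Along a line $n_1+\mathbb Z$, the $s$-th derivative of the phase is $\pm(s-1)!\,\Re(\zeta n^{-s})$.

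If $d=2$, discard $2s$ sectors of angle $N^{-\eta}$ around the zeros of this derivative, where $\eta>0$ is a small absolute constant. What remains of each line consists of $O(1)$ intervals. On these the derivative has size between $N^{-\eta}|\zeta|N^{-s}$ and $|\zeta|N^{-s}$, up to constants. Van der Corput's derivative test then saves a power of $N$. This proves (4.1).

By (LS) and (D), $\int_{\mathcal B}|\hat\alpha\hat\beta|^2\ll X^2L^{O(1)}$. This handles the set where $|\hat\gamma|\le P^dY^{-C}$. Let $\mathcal E$ be the rest of $\mathcal B$.

Put $i=\lceil\log(MN)/\log P\rceil$. The polynomial $\hat\gamma^{\,i}$ has length at most $(2^jP)^i$. Its coefficients are at most $(i!)^j\le L^{ij}$, and their absolute values sum to at most $O(P^d)^i$. Applying (LS) to it gives
$$|\mathcal E|\ll O(L^jY^{2C})^i\le Y^{(2C+1)i}\le x^{\delta},$$
provided $C_0$ is large in terms of $C$.

By duality, Schur's test and (4.1),
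$$\int_{\mathcal E}|\hat\beta|^2\le\|\beta\|_2^2\,\sup_{\xi\in\mathcal E}\int_{\mathcal E}|S(\xi/\xi')|\,d\xi'\ll N^{2d}.$$
Since $\hat\gamma\ll P^d$ and $\hat\alpha\ll M^dY^{-C}$, the lemma follows. ∎

In $\Sigma(\kappa_1)$, fix $a$, $b$ and $\theta\in\Theta$. Split the other six variables into classes modulo the denominator of $\theta$. We obtain $Y^{O(1)}$ sums of the form
$$H^{-d}\sum\gamma_q\alpha_m\beta_n\gamma'_p\alpha'_{m'}\beta'_{n'}\;G\Big(\frac{apm'n'}{bqmn},\,mn,\,q,\,p\Big).\tag{4.2}$$
Here $G(\omega,z,q,p)$ is $\Phi\big((bqz(1-\omega)-\nu(bq-ap))/H\big)$ times smooth cutoffs to $|z|\asymp MN$ and $|p|,|q|\asymp P$.

The function $G$ is supported on $|\omega-1|\ll1/MN$. A logarithmic derivative costs $O(MNY^{13})$ in $\omega$, and $O(Y^{13})$ in each other variable. Its Mellin transform on $(K_\infty^\times)^4$ is therefore
$$\ll X^{-1}\Big(1+\frac{|\xi|}{MNY^{13}}\Big)^{-100}\prod_{i=1}^3\Big(1+\frac{|\xi_i|}{Y^{13}}\Big)^{-100}.$$

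After Mellin inversion, the sum in (4.2) factors, up to a unimodular constant, as
$$\hat\gamma(\xi_2/\xi)\,(\hat\alpha\hat\beta)(\xi_1/\xi)\cdot\hat\gamma'(\xi_3\xi)\,(\hat\alpha'\hat\beta')(\xi).$$
Frequencies above $x^2$ are negligible. Cover the range of $\xi$ by balls of radius $MN$, and apply Cauchy's inequality and Lemma 8. This bounds (4.2) by $XP^dY^{O(1)-C}$.

Choose a large absolute $C$, and then fix $C_0$. We conclude that
$$\Sigma(\kappa_1)\ll XP^d.\tag{4.3}$$

## 5. A random model for the minor arcs

### 5.1. Random submatrices

The following lemma is in the spirit of Rudelson and Vershynin [RV].

**Lemma 9.** *Let $\mathcal K$ be a matrix. Let $\Pi_{i,\ell}$, for $1\le i\le s$, be independent random coordinate projections. For each $i$, assume that they act all on rows or all on columns, that $\Pi_i=\sum_\ell\Pi_{i,\ell}$ is always a projection, and that $\|\mathbb E\Pi_i\|\le\delta_i$.*

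*For $I\subset\{1,\dots,s\}$, an **$I$-section** is a matrix obtained from $\mathcal K$ by applying, for each $i\in I$, one possible value of one $\Pi_{i,\ell}$. Suppose that, for every $I$, all $I$-sections have norm at most $\sigma\prod_{i\notin I}\delta_i^{-1/2}$.*

*Let $n$ bound the dimensions of $\mathcal K$ and the total number of sections. Then, with probability at least $1-sn^2e^{-L}$, applying all the $\Pi_i$ to $\mathcal K$ gives a matrix of norm at most $(L+2)^{s/2}\sigma$.*

*Proof.* Let $X_\ell$ be independent positive semidefinite matrices of dimension at most $n$ and norm at most $R$. The matrix Chernoff inequality [Tr, Theorem 1.1] implies
$$\Big\|\sum X_\ell\Big\|\le2\Big\|\sum\mathbb EX_\ell\Big\|+LR$$
except with probability $ne^{-L}$.

Say $\Pi_s$ acts on rows. Take $X_\ell=\mathcal B^*\Pi_{s,\ell}\mathcal B$, where $\mathcal B$ is an $I$-section and $s\notin I$. Every value of $\Pi_{s,\ell}\mathcal B$ is an $(I\cup\{s\})$-section. Therefore, except with probability $n^2e^{-L}$, all such $\mathcal B$ satisfy
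$$\|\Pi_s\mathcal B\|^2\le(L+2)\sigma^2\prod_{i\notin I,\ i<s}\delta_i^{-1}.$$
Then $\Pi_s\mathcal K$ satisfies the hypothesis with $s-1$ and $(L+2)^{1/2}\sigma$ in place of $s$ and $\sigma$. Induct on $s$. ∎

### 5.2. The model

Put $J=\lfloor L^{1/5}\rfloor$ and $Z=\exp(L^{1/4})$. A **label** consists of an element $\sim Y_0$ together with a $J$-element subset of each $\mathcal P_i$. We write $g$ both for a label and for the product of its entries. The size of $g$ and the number of labels are both $Z^{o(1)}$.

Let $a,b$ be coprime tuples as in §3. Two labels $g,g'$ are **linked** by $(a,b)$ if they arise by adjoining the same $J-1$ primes of each $\mathcal P_i$ to the tuples $b$ and $a$, respectively. Then
$$g=Db,\qquad g'=Da,$$
where $D$ is the product of the adjoined primes. The two labels determine $D$, $a$ and $b$. We need three counts.

- Each coprime pair links exactly $\mathcal D=\prod_i\binom{|\mathcal P_i|-2}{J-1}$ pairs of labels.
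- There are $O(\mathcal DY^dJ^{-k})$ labels, since $\binom nJ/\binom{n-2}{J-1}=\frac{n(n-1)}{J(n-J)}$.
- Each label is linked to $O(J^kY^d)=O(Y^{2d})$ labels.

Let $\phi,\psi:\mathcal O^2\to\mathcal O$ be arbitrary linear forms. If $\phi$ is surjective modulo $g$, let $\Gamma_g$ be its kernel modulo $g$. This lattice has a basis of determinant $g$.

Call $(g,v)$ **admissible** if $\phi$ is surjective modulo $g$ and
$$v\in\Gamma_g,\qquad |v|\le Z,\qquad \psi(v)\sim N,\qquad v\notin e\Gamma_g\ \text{ whenever }|e|>Y^{30}.$$
For such a pair, define a norm on $K_\infty^2$ by
$$\|y\|_{g,v}=\max\Big(\frac{|\psi(y)|}{N},\ \frac{|\det(v,y)|}{|g|P}\Big).$$
Call the pair **good** if also $\|y\|_{g,v}>P^{-2/3}$ for all nonzero $y\in\Gamma_g$.

Let $\mathcal K$ have rows $(g,q,v)$ and columns $(g',p,v')$, with $(g,v)$ and $(g',v')$ admissible. Its entry is
$$c(a,p)c'(b,q)\,\kappa\Big(\frac{\det(v,v')}{D}-\nu(bq-ap)\Big)\tag{5.1}$$
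if $g,g'$ are linked by $(a,b)$, and zero otherwise. Let $\mathcal K^{\rm good}$ be its restriction to good pairs.

Call a row **selected** if $\phi\not\equiv0$ and $\phi(v)\equiv0$ modulo each prime of $q$. Define selected columns in the same way, using $p$. Let $\mathcal S$ and $\mathcal S^{\rm good}$ be the selected submatrices of $\mathcal K$ and $\mathcal K^{\rm good}$.

We will apply Lemma 9 with one index $i$ for each slot. A nonzero section is obtained by choosing some slots, fixing a prime in each, and requiring $v$ (or $v'$) to lie on a fixed line modulo that prime. Let $q^*$ and $p^*$ be the products of the primes fixed for rows and for columns.

**Lemma 10.** *Every section has norm $\ll\sigma\,(P^2/|p^*q^*|)^{d/2}$, where $\sigma=Y^{41d}$ for $\mathcal K$ and $\sigma=J^{k/2}$ for $\mathcal K^{\rm good}$.*

*Proof.* Fix a row $(g,q,v)$ and put $P_*=P/|p^*|$. There are $O(P_*^d)$ possible values of $p$. For a column with nonzero entry, put $y=bv'$. Then
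$$y\in\Gamma_g,\qquad \det(v,y)/g=\det(v,v')/D,\qquad \|y\|_{g,v}\ll Y.$$
All the bounds below for absolute row sums have symmetric versions for column sums.

*Step 1: the matrix $\mathcal K$.* Write $v=ev_0$, with $v_0$ primitive in $\Gamma_g$ and $|e|\le Y^{30}$. Vectors $y$ with the same value of $\det(v,y)$ differ by multiples of $v_0$. So only $O(Y^{31d})$ of them have $\psi(y)\ll YN$. By (3.3), the row sum is $\ll Y^{2d}\,Y^{8d}\,Y^{31d}P_*^d$. Schur's test gives the first claim.

*Step 2: coordinates at a good pair.* In the two coordinates that define $\|\cdot\|_{g,v}$, a basis of $\Gamma_g$ has determinant $\asymp1/P$. Let $e_1$ be a shortest nonzero vector, of length $l$. By goodness and Minkowski's theorem, $P^{-2/3}<l\ll P^{-1/2}$.

Since $\mathcal O$ is principal, $e_1$ extends to a basis with $\det(e_1,e_2)=g$. Reducing $e_2$ modulo $e_1$, we may assume that it has length $\ll1/(lP)$. By Cramer's rule, every $y=y_1e_1+y_2e_2$ of length $O(Y)$ lies in a box
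$$|y_i|\le X_i,\qquad X_1X_2\asymp Y^2P,\qquad YP^{1/3}\ll X_i\ll YP^{2/3}.\tag{5.2}$$

*Step 3: sections of $\mathcal K^{\rm good}$ with at least one prime fixed.* Treat the kernels $\kappa_0$ and $\kappa_1$ separately. We claim that the row sums are bounded, up to constants, as follows.

| kernel | $p^*=1$ | $p^*\ne1$ |
|---|---|---|
| $\kappa_0$ | $J^kP_*^d$ | $P_*^d$ |
| $\kappa_1$ | $Y^{24d}P_*^d$ | $Y^{-24d}P_*^d$ |

At least one of $p^*,q^*$ differs from $1$, so Schur's test then gives the lemma for these sections.

For $\kappa_1$, multiply the pointwise bound (3.3) by the $O(Y^{2d})$ linked labels, the $O(P_*^d)$ values of $p$, and the $O((Y^2P)^d)$ points of the box (5.2). If $p^*\ne1$, then $y$ lies on a line modulo some $p_i$. Such a line contains a proportion $\ll(P_i^{-1}+P^{-1/3})^d\ll Y^{-48d}$ of the box. This proves the second line of the table.

For $\kappa_0$ we have
$$\det(v,y)/g=\nu(bq-ap),\tag{5.3}$$
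so $y$ and the linked label determine $p$. There are three cases.

(a) *No column prime is fixed.* The vector $y$ lies in $b\Gamma_{g'}$, which has index $\mathcal N(ab)$ in $\Gamma_g$ and contains $ab\Gamma_g$. On this lattice, the $\mathcal O$-linear map $y\mapsto\det(v,y)/g\bmod a$ must take the value $\nu bq$. If it does, its image has $\gg\mathcal Na$ elements, because $(bq,a)=1$.

So $y$ lies in one coset of a lattice that has index $\gg Y^{3d}$ and contains $ab\Gamma_g$. By (5.2), there are $O((P/Y)^d)$ such $y$. Summing over the $O(J^kY^d)$ linked labels gives $O(J^kP^d)$.

(b) *Some but not all column primes are fixed.* Modulo $p^*$, the right side of (5.3) is the unit $\nu bq$. Together with the prescribed lines, this determines $y$ modulo $p^*$. For each linked label, the number of $y$ is therefore
$$\ll\prod_{i=1}^2\Big(1+\frac{X_i}{|p^*|}\Big)^d\ll P_*^d\Big(\frac{Y^2}{|p^*|}+\frac{Y}{P^{1/3}}+\frac1{P_*}\Big)^d\ll P_*^dY^{-2d}.$$
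Now sum over the linked labels.

(c) *All column primes are fixed, so $p=p^*$.* Take two solutions $(a,b,y)$ and $(\tilde a,\tilde b,\tilde y)$. The vector $y^*=\tilde by-b\tilde y$ lies on the prescribed lines, and
$$\det(v,y^*)/g=\nu p(\tilde ab-a\tilde b).$$
By (5.3), the form $\det(v,\cdot)$ is not identically zero on any of these lines. Hence $y^*\in p\Gamma_g$. But $\|y^*/p\|_{g,v}\ll Y^2/P$, so goodness forces $y^*=0$.

Thus $a/b=\tilde a/\tilde b$, and the two columns have the same vector $v'$. Since the pairs are coprime, there are $O(1)$ solutions. This completes the table.

*Step 4: the whole matrix $\mathcal K^{\rm good}$.* It suffices to show that the block belonging to each linked pair $g,g'$ has norm $\ll(P/Y^2)^d$. In such a block $a$ and $b$ are fixed. The factors $c(a,p)$ and $c'(b,q)$ therefore act as diagonal contractions, and we may omit them.

Choose a $K_\infty$-linear form $\psi'$ with $\det(v,v')=\psi'(v)\psi(v')-\psi(v)\psi'(v')$. At a nonzero entry, the slopes $\psi'/\psi$ of $v$ and $v'$ differ by $O(|g|P/N^2)$. Divide $K_\infty$ into cells of side $|g|P/N^2$. Each column meets the rows of $O(1)$ cells. So it suffices to treat the rows of one cell and the columns that meet them.

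Take the basis of Step 2 at one of these rows. All the vectors $v$ and $y=bv'$ then lie in the box (5.2). Our matrix is a submatrix of the operator on $\ell^2(\mathcal O\times\text{box})$ with kernel
$$\big((n,v),(n',y)\big)\mapsto\kappa(v_1y_2-v_2y_1-n+n').$$
Take the Fourier transform in $n$. At frequency $\theta$, the operator becomes $\tilde\kappa(\theta)$ times a tensor product of two exponential matrices. Its norm is
$$|\tilde\kappa(\theta)|\,\|E_\theta\|^2,\qquad E_\theta=\big(\mathrm e(\theta z_1z_2)\big)_{|z_1|\le X_1,\ |z_2|\le X_2}.$$

By Dirichlet's theorem there is a reduced fraction $u/r$ with $|r|\le P/Y^4$ and $|r\theta-u|\ll Y^4/P$.

If $|r|\le Y^4$, then (3.4) and the trivial bound $\|E_\theta\|^2\ll(Y^2P)^d$ suffice.

If $|r|>Y^4$, divide the range of $z_1$ into cells whose diameter is a small multiple of $|r|$. Within each cell the points $\theta z_1$ are $\gg1/|r|$-separated. By (LS),
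$$\|E_\theta\|^2\ll\big((1+X_1/|r|)(X_2+|r|)\big)^d\ll(P/Y^2)^d.$$
This completes the proof. ∎

## 6. From the model to the determinant sum

Write $|\phi|$ for the largest absolute value of a coefficient of $\phi$, and put $R=\lfloor L^{1/2}\rfloor$.

**Lemma 11.** *Apart from an exceptional proportion $O(e^{-R})$, the forms $\phi$ with $|\phi|\le ZM$ satisfy*
$$\|\mathcal S\|\ll L^jY^{41d},\qquad \|\mathcal S^{\rm good}\|\ll L^jJ^{k/2}$$
*simultaneously for all $\psi$ with $|\psi|\le ZN$.*

*Proof.* The two bounds have the same proof. Write $\mathcal S$ for either matrix and $\sigma$ for the corresponding constant of Lemma 10. Fix $\psi$.

First let $\phi$ be uniform modulo the product of all labels and all slot primes. Condition on $\phi$ modulo the labels. This fixes $\mathcal K$, while the reductions of $\phi$ at the slot primes remain independent and uniform.

An admissible $v$ is nonzero modulo each slot prime $\ell$, because $\ell\nmid g$ and $|\ell|>Y^{30}$. It is therefore selected at $\ell\sim P_i$ with probability at most $P_i^{-d}$. Lemmas 9 and 10 give $\|\mathcal S\|\le CL^j\sigma$ for a constant $C$, except with probability $Z^{O(1)}e^{-L}$. The dimensions are $Z^{O(1)}$ and the entries are bounded, so
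$$\mathbb E\operatorname{tr}(\mathcal S\mathcal S^*)^R\le Z^{O(1)}(CL^j\sigma)^{2R}.\tag{6.1}$$

Expand the trace as a sum over $Z^{O(R)}$ sequences of potential rows and columns. Each term depends on $\phi$ only modulo the product of the labels and slot primes occurring in it. This modulus has size at most $Z^R\le\exp(L^{3/4})$, whereas $M\ge x^{1/30}$. So (6.1) remains true when $\phi$ is uniform in the box $|\phi|\le ZM$. By Markov's inequality, $\|\mathcal S\|\le2CL^j\sigma$ outside a proportion $Z^{O(1)}4^{-R}$ of that box.

It remains to vary $\psi$. The identity
$$\psi(v)y-\psi(y)v=\det(v,y)\,(-\psi_2,\psi_1)$$
shows that any $y$ violating goodness has $|y|\le Z^2$. Hence $\mathcal S$ depends on $\psi$ only through the comparisons of $|\psi(y)|$ with $NP^{-2/3}$, $N$ and $2N$, for $|y|\le Z^2$.

Each $|\psi(y)|^2$ is a linear function of the Hermitian matrix $(\psi_i\overline{\psi_{i'}})$, which lies in a real space of dimension at most four. An arrangement of $Z^{O(1)}$ hyperplanes in that space has $Z^{O(1)}$ faces. A union bound over the faces finishes the proof, since $Z^{O(1)}4^{-R}\ll e^{-R}$. ∎

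Group the variables of $\Sigma(\kappa)$ into the triples $(q,m,n')$ and $(p,m',n)$. Call $(q,m,n')$ **admissible** if $|\gcd(qm,n')|\le Y^{30}$. Call it **good** if, in addition, no nonzero $(y_1,y_2)\in\mathcal O^2$ satisfies
$$|y_2|\le NP^{-2/3},\qquad |qmy_2-n'y_1|\le P^{1/3}.\tag{6.2}$$
Use the same terms for $(p,m',n)$. Let $\Sigma(f,f')$ be the sum $\Sigma(\kappa)$ with $\alpha_m\beta'_{n'}$ and $\alpha'_{m'}\beta_n$ replaced by 1-bounded functions $f(q,m,n')$ and $f'(p,m',n)$.

**Lemma 12.** *If $f$ and $f'$ are supported on admissible triples, then*
$$\Sigma(f,f')\ll L^j\sigma\,Y^dJ^{-k}\|f\|_2\|f'\|_2+X$$
*with $\sigma=Y^{41d}$. If both are supported on good triples, the same holds with $\sigma=J^{k/2}$.*

*Proof.* To a label $g$ and a triple $(q,m,n')$ attach a row with vector $z=(gqm,n')$. Similarly, attach columns with vectors $z'=(g'pm',n)$. For linked labels,
$$\det(z,z')/D=bqmn-apm'n'.$$
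Thus $\mathcal D\,\Sigma(f,f')$ is the bilinear form with entries (5.1) on these rows and columns. It is evaluated at the lifts of $f$ and $f'$ that ignore the label.

At a nonzero entry, $|z_1/z_2-z'_1/z'_2|\le Z^{1/3}/N^2$. Divide $K_\infty$ into cells of this side, and split the form according to the cell containing the slope $z_1/z_2$ of the row.

In each occupied cell choose a row vector, and write it as $eu$ with $u$ primitive. Then $|e|\le|g|Y^{30}\le Z^{1/3}$. Complete $u$ to a matrix $\gamma\in SL_2(\mathcal O)$ with columns $u,u^*$ and $|u_2^*|\ll|u_2|$. The determinant equation gives $|u_1^*|\ll|u_1|$. The top and bottom rows $\phi,\psi$ of $\gamma$ therefore satisfy
$$M/Z\le|\phi|\le ZM,\qquad |\psi|\ll N.$$

Let $z$ be a row or column vector whose slope lies in this cell or an adjacent one, and put $v=\gamma^{-1}z$. Then
$$v_2=\det(u,z)\ll Z^{1/3},\qquad v_1\ll|z_2/u_2|+|v_2|\ll Z^{1/3}.$$
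Moreover $\gamma\Gamma_g=g\mathcal O\times\mathcal O$. So $v$ is admissible and selected in the model for $(\phi,\psi)$, and it is good exactly when its triple is good. The part of the form belonging to the cell is thus given by a submatrix of $\mathcal S$, or of $\mathcal S^{\rm good}$ in the second case.

For cells with nonexceptional $\phi$, apply Lemma 11 and then Cauchy's inequality over the cells. Their total is $\ll L^j\sigma\|f\|_2\|f'\|_2$ times the number of labels. Dividing by $\mathcal D$ gives the first term of the bound.

Distinct cells have distinct matrices $\gamma$. For a given $\phi$, the possible $\psi$ differ by multiples of $\phi$. Since $M\le N$, there are $O((ZN/M)^d)$ of them. The number of cells with exceptional $\phi$ is therefore
$$\ll e^{-R}(ZM)^{2d}(ZN/M)^d=e^{-R}Z^{3d}X.$$
Each contributes at most $Z^{O(1)}$, so together they contribute $O(X)$. ∎

**Proof of Proposition 7.** We split $\Sigma(\kappa)$ into three parts.

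*Some triple is inadmissible.* By symmetry, suppose that $e=\gcd(qm,n')$ has $|e|>Y^{30}$. Fix $a$, $b$ and the argument $s$ of $\kappa$. For given $p$ and $q$, the solutions have the form
$$(mn,\,m'n')=(n_1+aph,\ n_2+bqh),$$
where $h$ ranges over a ball with $O(X(YP)^{-d})$ points. The element $e$ divides
$$\Delta=bqmn-apm'n'=s+\nu(bq-ap).$$

For each $q$, only $O(P^dY^{-30d})$ values of $p$ have $(\Delta,q)\ne1$. For all other $p$, the element $\Delta$ is small and nonzero, and $e$ is one of its $O(L)$ divisors. Then $e$ divides both $mn$ and $m'n'$, which confines $h$ to one class modulo $e$.

So there are $O(XP^dY^{-31d}L)$ relevant triples $(p,q,h)$. By Cauchy's inequality and (D), the sum of $\tau(mn)\tau(m'n')$ over them is $O(XP^dY^{-16d}L^{O(1)})$. Summing over $a$, $b$ and $s$ with (3.3) gives $O(XP^d)$.

*Both triples are admissible, and one is not good.* In (6.2), both $y_1$ and $y_2$ must be nonzero, because $M,N>P$. Put $z=qmy_2$ and $s=z-n'y_1$. By Cauchy's inequality and (D), the number of triples for which (6.2) has a solution is
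$$\ll\sum_{|s|\le P^{1/3}}\ \sum_{\substack{|z|\ll MNP^{1/3}\\ z\ne0,s}}\tau(z)^2\tau(z-s)\ll XP^{2d/3}L^{O(1)}.$$
There are $O(XP^d)$ triples in all. By Lemma 12, this part is $\ll Y^{42d}L^{j+O(1)}XP^{5d/6}\ll XP^d$.

*Both triples are good.* Lemma 12 gives $O(L^jJ^{-k/2}X(YP)^d)$.

Together with (4.3), these bounds prove Proposition 7, and hence Theorem 6. ∎

## 7. Prime pairs: Theorems 1, 2 and 5

We use the following criterion of Arratia, Kochman and Miller [AKM]. Consider a sequence of random multisets in $(0,1]$ with sum at most $1$. Suppose that, for all disjoint intervals $[u_i,v_i]\subset(0,1)$ with $\sum v_i<1$,
$$\mathbb E\prod_i\#\{\text{points in }[u_i,v_i]\}\longrightarrow\prod_i\log(v_i/u_i).\tag{7.1}$$
Then the decreasing rearrangements converge to $\mathrm{PD}(1)$. In particular, this gives Billingsley's theorem for the prime factors of a random ideal of $\mathcal O$.

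**Lemma 13.** *For every $\varepsilon>0$ there is $j$ with the following property. For every $k$, every sufficiently large fixed $B$, and large $x$, all but a proportion $\varepsilon$ of the ideals of norm at most $L^B$ are $(k,j)$-factorable.*

*Proof.* Let $V_1>V_2>\cdots$ have law $\mathrm{PD}(1)$. We claim that almost surely
$$V_i>C_0(1-V_1-\dots-V_i)\quad\text{for some }i.\tag{7.2}$$

Realize the $V_i$ as the normalized points of a Poisson process of intensity $e^{-u}du/u$. The intervals $(\eta^{s+1},\eta^s]$, for $s\ge1$, are empty independently, each with probability at least $\eta$. Take the first empty one. The sum of the points below it has conditional mean at most $\eta^{s+1}$. This sum is therefore less than $\eta^s/C_0$, except with probability at most $C_0\eta$. Also, some point exceeds $\eta$, except with probability $O(\eta)$. Letting $\eta\to0$ proves the claim.

Choose $j$ so that (7.2) holds for some $i\le j$ with probability greater than $1-\varepsilon/3$. Then choose $\eta>0$ so that, with probability greater than $1-\varepsilon/3$, we have $V_i-V_{i+1}>\eta$ for all $i\le j+k$.

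These are open conditions on finitely many coordinates. By Billingsley's theorem, they hold for the normalized logarithms of the prime factors of all but a proportion $\varepsilon$ of the ideals. We may also assume that these ideals have norm at least $L^{B/2}$.

Take $p$ to be the product of the $i$ largest prime factors, and $\ell_k,\dots,\ell_1$ to be the next $k$. This factorization works if $B\ge4k/\eta$. ∎

Let $P(z)$ be the product of the rational primes up to $z$. With $h$ a Haar-random unit of the profinite completion of $\mathcal O$, define
$$\mathfrak S(t;n_0)=\lim_{z\to\infty}\prod_{\ell\le z}\Big(1-\frac1\ell\Big)^{-1}\operatorname{Prob}\big(th+\nu\equiv n_0\ (f),\ (th+\nu,P(z))=1\big).$$

**Proposition 14.** *In the setting of Theorem 6, let $k\ge\max(10,k_0(4,j))$. Then*
$$\sum_{\substack{\mathcal Nt\le Q\\ t\ (k,j)\text{-factorable}}}\Bigg|\sum_{\substack{0<\mathcal N(th)\le x\\ th+\nu\equiv n_0\ (f)}}\Lambda(h)\Lambda(th+\nu)-\mathfrak S(t;n_0)\frac{wx}{\mathcal Nt}\Bigg|\ll xL^{-3}.$$
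*Moreover, $\mathfrak S(t;n_0)$ is either $0$ or $\gg1$.*

*Proof.* Theorem 6, with $F=\Lambda/L$, replaces $\Lambda(th+\nu)$ by $\Lambda_Q(th+\nu)$. By (SW), the resulting sum is, up to a negligible error,
$$\frac{wx}{\varrho\,\mathcal Nt}\sum_{\mathcal Nr\le Q}\frac{\mu(r)}{\varphi(r)}\,\mathbb E_h\big[1_{th+\nu\equiv n_0\ (f)}\,c_r(th+\nu)\big].$$
A prime $\ell\mid r$ not dividing $\nu f$ contributes the factor $(\mathcal N\ell-1)^{-1}$ if $\ell\mid t$, and $-(\mathcal N\ell-1)^{-2}$ otherwise. So the series over $r$ converges absolutely, with tail $O(Q^{-1/2})$. This is negligible, since $Q\ge L^k$ if any factorable $t$ exists.

To identify the series, sum it over $r\mid P(z)$ and use
$$\sum_{r\mid P(z)}\frac{\mu(r)}{\varphi(r)}c_r(n)=\frac{\mathcal NP(z)}{\varphi(P(z))}\,1_{(n,P(z))=1},\qquad \frac{\mathcal NP(z)}{\varrho\,\varphi(P(z))}\sim\prod_{\ell\le z}\Big(1-\frac1\ell\Big)^{-1}.$$

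Finally, the Euler factors away from $2\nu f$ are at least $1-(\mathcal N\ell-1)^{-2}$. The remaining factor takes only finitely many values. ∎

**Proof of Theorem 5.** Take $\mathcal O=\mathbb Z$ and $f=1$. The proof of Proposition 14 applies with $F$ restricted to $h>0$, which removes the factor $w$. The error then exceeds $x/(tL)$ for only $O(TL^{-2})$ factorable $t\le T$. Lemma 13 completes the proof. ∎

Now let $\mathcal O$ be the ring of integers of the CM field $K$, which has class number one. Put $\nu=1$ and $f=2N_E$. By Deuring's theory there is a subgroup $\mathcal H\subset(\mathcal O/f)^\times$ of index $w$ with the following property. For ordinary $p\nmid f$, the two Frobenius eigenvalues $\pi,\bar\pi$ are exactly the elements of norm $p$ whose classes lie in $\mathcal H$. Also $n_p=\mathcal N(\pi-1)$.

**Proof of Theorem 1.** For a positive integer $t$, let $\mathfrak t$ run over generators of the ideals of norm $t$, one for each ideal.

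Ordinary primes have density $1/2$, and their Frobenius elements equidistribute among the profinite units lying over $\mathcal H$. The substitution $\pi=1+\mathfrak th$ scales additive Haar measure by $1/t$. Hence
$$C_{E,t}=\frac{w}{2t}\sum_{\mathfrak t}\sum_{n_0\in\mathcal H}\mathfrak S(\mathfrak t;n_0).\tag{7.3}$$
In particular, $C_{E,t}\gg1/t$ whenever it is nonzero.

Choose $j$ by Lemma 13, then $k$ by Proposition 14, and then $B_0$ by Lemma 13. Factorability depends only on the norm. So the norms $t\le T$ of nonfactorable ideals have total weight $O(\varepsilon T)$, with an absolute constant.

Among the other norms, the errors in Proposition 14, summed over $\mathfrak t$ and $n_0$, exceed $x/(tL)$ for only $O(TL^{-2})$ values of $t$. These have total weight $o(T)$, since $r_K(t)\ll L$. For all remaining $t$, (7.3) gives
$$\sum_{\mathfrak t}\ \sum_{\substack{0<\mathcal N(\mathfrak th)\le x\\ \mathfrak th+1\bmod f\,\in\,\mathcal H}}\Lambda(h)\Lambda(\mathfrak th+1)=2C_{E,t}\,x+O\Big(\frac{x}{tL}\Big).$$

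Prime powers, primes of degree two, and the boundary of the region contribute $x^{1/2+o(1)}$. Only $O(x/(tL^4))$ terms have $\mathcal N(\mathfrak th)\le xL^{-5}$. Every other nonzero term equals $L^2(1+O(\log L/L))$. Each prime $p$ counted by $\pi_{E,t}(x)$ in this range occurs twice, through $\pi$ and $\bar\pi$. This proves the theorem, after rescaling $\varepsilon$. ∎

**Proof of Theorem 2.** Let $\pi_0$ be a Frobenius element at $p_0$. Write $\pi_0-1=\mathfrak t_0h_0$, where $\mathfrak t_0$ is composed of primes dividing $f$ and $(h_0,f)=1$. Then $\mathcal N\mathfrak t_0=t_0$.

For every $s$ coprime to $f$, the class $h\equiv h_0s^{-1}\pmod f$ shows that $\mathfrak S(\mathfrak t_0s;\pi_0)\gg1$. This also proves the assertion before Theorem 1 about the total weight of the $t$ with $C_{E,t}>0$.

Put $k=m-2$. Let $s$ be a product of $k+1$ primes of degree one, taken from successive ranges
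$$L^{B_i}<|\ell|\le L^{B_i'}\qquad(1\le i\le k+1).\tag{7.4}$$
Take $B_i'=2B_i$. Let the $B_i$, depending only on $m$, grow so fast that $\mathfrak t_0s$ is $(k,1)$-factorable.

Since $\sum_s1/\mathcal Ns\gg1$, Proposition 14 gives $\gg x/L^2$ Frobenius elements $\pi=1+\mathfrak t_0sh$ of norm at most $x$, with $h$ a prime of degree one and $\mathcal Nh>x^{1/2}$. For these, $n_p/t_0=\mathcal Ns\,\mathcal Nh$ has the required form. ∎

## 8. Factorization statistics and primitive points

**Proof of Theorem 3.** We prove the result with $\pi$ restricted to any fixed reduced class $n_0\bmod f$, for any modulus $f$. Let $\mathbb E$ denote the average over $\pi$ in this class with $\mathcal N\pi\le x$, weighted by $\Lambda(\pi)$. For bounded functions, this agrees up to $o(1)$ with the uniform average over primes of degree one.

Fix $\varepsilon>0$ and $k=k_0(1,1)$. Let $\mathcal R_i$ be the set of prime generators in the $i$-th range (7.4). Choose the exponents so that
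$$\mathcal L_i:=\sum_{\ell\in\mathcal R_i}\frac1{\mathcal N\ell}\ge\frac{k+1}{\varepsilon^2},$$
and so that every $t\in\mathcal R_1\cdots\mathcal R_{k+1}$ is $(k,1)$-factorable. Let $Q=L^B$ exceed the norms of all these $t$. Put
$$W(n)=\prod_i\mathcal L_i^{-1}\#\{\ell\in\mathcal R_i:\ell\mid n\}.$$
By (SW), $\mathbb EW(\pi-1)=1+o(1)$ and $\mathbb EW(\pi-1)^2=\prod_i(1+\mathcal L_i^{-1})+o(1)$. So inserting the factor $W(\pi-1)$ changes the mean of a bounded function by $O(\varepsilon)$.

For the Liouville function, expand $W$ and write $\pi-1=th$. Apply Theorem 6 with $F(h)=\lambda(\mathcal Nh)$. The resulting sums against $\Lambda_Q$ are negligible by (M). Hence $\mathbb E\lambda(\mathcal N(\pi-1))=O(\varepsilon)+o(1)$.

Next take intervals as in (7.1). Let $F(n)$ count the tuples of prime ideals $\varpi_i\mid n$ with $x^{u_i}\le\mathcal N\varpi_i\le x^{v_i}$. This function is bounded, and $F(th)=F(h)$. Theorem 6 again replaces $\Lambda$ by $\Lambda_Q$.

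Fix $t$ and $e=\prod_i\varpi_i$. The variable $\pi$ now runs over one reduced class modulo $tef$, and $\mathcal N(tef)\le x^{1-\eta}$ for some fixed $\eta>0$. For squarefree $r$, the mean of $c_r$ on this class is $\mu(r)$ if $r\mid tef$, and zero otherwise. By lattice-point counting, the sum of $\Lambda_Q$ over the class is
$$(1+o(1))\frac{wx}{\varphi(f)\,\mathcal N(te)}.$$
Summing over $t$ and $e$ gives
$$\mathbb E\,W(\pi-1)F(\pi-1)\longrightarrow\prod_i\log(v_i/u_i).$$
Letting $\varepsilon\to0$ proves (7.1) for the prime ideal factors of $\pi-1$.

Finally, only $O(x^{1-\eta})$ elements of norm $O(x)$ are divisible by an inert prime exceeding $x^\eta$. So, with probability $1-o(1)$, the large prime factors of $n_p$ are exactly the norms of the large prime ideal factors of $\pi-1$. ∎

**Proof of Theorem 4.** Let $i(p)$ be the index of $\langle\mathbf P\rangle$ in $E(\mathbb F_p)$. For a prime $\ell$, put $K_\ell=K(E[\ell],\ell^{-1}\mathbf P)$. For all large $\ell$, CM theory and the theorem of Bashmakov and Ribet [Ri] give
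$$\operatorname{Gal}(K_\ell/K)\cong(\mathcal O/\ell)\rtimes(\mathcal O/\ell)^\times.$$
Write the Frobenius at a prime above an ordinary $p\nmid\ell N_E$ as $(v,\pi)$.

Suppose that $\ell\mid i(p)$. Then either $E[\ell]\subset E(\mathbb F_p)$, or $\ell\mid n_p$ and $\mathbf P\in\ell E(\mathbb F_p)$. In the first case $\pi\equiv1\pmod\ell$. In the second, $\pi-1$ is not invertible modulo $\ell$, and $v\in(\pi-1)(\mathcal O/\ell)$. These conditions define a proportion $O(\ell^{-2})$ of the Galois group.

The field $K_\ell$ has degree $O(\ell^4)$ and logarithmic discriminant $O(\ell^4\log\ell)$. By (QRH) and the effective Chebotarev theorem ([LO]; see [FSW] for a fixed zero-free half-plane),
$$\#\{p\le x\text{ ordinary}:\ell\mid i(p)\}\ll\frac{x}{\ell^2L}+x^{63/64}\ell^{O(1)}.$$
Fix a sufficiently small absolute $\eta>0$, and let $z$ be large. The ordinary primes $p\le x$ for which $i(p)$ has a prime factor in $(z,x^\eta]$ then number
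$$O\Big(\frac{x}{zL}\Big)+o\Big(\frac xL\Big).\tag{8.1}$$

Now impose $\pi\equiv\pi_0\pmod{2N_E\mathfrak t_0}$. Also require $\pi\not\equiv0,1$ modulo every prime ideal that divides $P(z)$ but not $2N_E$. These conditions define a union of reduced classes of density $\gg(\log z)^{-2}$. On these classes, $n_p/t_0$ is an integer with no prime factor up to $z$.

Theorem 3 was proved for each class separately. So for large $x$ there are
$$\gg\frac{\rho(1/\eta)\,x}{L\log^2z}$$
such primes with $n_p$ free of prime factors above $x^\eta$. The implied constant is independent of $z$.

For a sufficiently large fixed $z$, this is more than twice (8.1). Thus, for a positive proportion of primes, $i(p)$ divides $n_p$ and is coprime to $n_p/t_0$. For these primes $i(p)\mid t_0$. ∎

## References

[AKM] R. Arratia, F. Kochman, V. S. Miller, *Extensions of Billingsley's theorem via multi-intensities*, preprint, 2014.

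[BCD] A. Balog, A. C. Cojocaru, C. David, *Average twin prime conjecture for elliptic curves*, Amer. J. Math. 133 (2011).

[BJ] R. Barbulescu, F. Jouve, *ECM and the Elliott–Halberstam conjecture for quadratic fields*, arXiv:2212.11724.

[Coj] A. C. Cojocaru, *Reductions of an elliptic curve with almost prime orders*, Acta Arith. 119 (2005).

[Col] M. D. Coleman, *A zero-free region for the Hecke L-functions*, Mathematika 37 (1990).

[CT] Cureton and Thorner, *A quasi-Riemann hypothesis for Dedekind zeta functions*, Axiom Math preprint, hexagon:2610.00200, 2026.

[FSW] C. Frei, E. Sofos, M. Widmer, *Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields*, arXiv:2610.18491.

[GM] R. Gupta, M. R. Murty, *Primitive points on elliptic curves*, Compositio Math. 58 (1986).

[HR] H. A. Helfgott, M. Radziwiłł, *Expansion, divisibility and parity*, arXiv:2103.06853.

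[Hu] S. D. Hughes, *Two-point Chowla and multiplicative functions at shifted primes*, arXiv:2612.15815.

[IJ] H. Iwaniec, J. Jiménez Urroz, *Orders of CM elliptic curves modulo p with at most two primes*, Ann. Sc. Norm. Super. Pisa (5) 9 (2010).

[JU] J. Jiménez Urroz, *Almost prime orders of CM elliptic curves modulo p*, ANTS VIII, 2008.

[Ko] N. Koblitz, *Primality of the number of points on an elliptic curve over a finite field*, Pacific J. Math. 131 (1988).

[Lee] S. Lee, *Divisibility estimates for Gaussian norms and almost-prime orders of a CM elliptic curve*, arXiv:2610.20010.

[Liu] B. Liu, *Zero-free half-planes for Hecke L-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[LO] J. C. Lagarias, A. M. Odlyzko, *Effective versions of the Chebotarev density theorem*, in Algebraic Number Fields, Academic Press, 1977.

[LT] S. Lang, H. Trotter, *Primitive points on elliptic curves*, Bull. Amer. Math. Soc. 83 (1977).

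[MR] K. Matomäki, M. Radziwiłł, *Multiplicative functions in short intervals*, Ann. of Math. 183 (2016).

[O1] OpenAI, *The Poisson–Dirichlet law for prime predecessors*, preprint, github.com/openai/math, 2026.

[O2] OpenAI, *Primitive roots for every admissible integer base*, preprint, ibid., 2026.

[O3] OpenAI, *The Quasi-Riemann Hypothesis: a zero-free half-plane Re s > 7/8*, preprint, ibid., 2026.

[Ri] K. Ribet, *Kummer theory on extensions of abelian varieties by tori*, Duke Math. J. 46 (1979).

[RV] M. Rudelson, R. Vershynin, *Sampling from large matrices: an approach through geometric functional analysis*, J. ACM 54 (2007).

[Tr] J. A. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).

[Xie] L. Xie, *Almost prime orders of elliptic curves over prime power fields*, arXiv:2504.18732.

[Zy] D. Zywina, *A refinement of Koblitz's conjecture*, Int. J. Number Theory 7 (2011).
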